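\documentclass[oneside, abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark*}{Remark}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}\newcommand{\Sph}{\mathbb S}\newcommand{\F}{\mathsf F}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\MT}{\mathrm{MT}}\newcommand{\bs}{\mathbin\natural}
\newcommand{\BDiff}{\mathrm{BDiff}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
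\newcommand{\BGL}{\mathrm{BGL}}\newcommand{\BSL}{\mathrm{BSL}}\newcommand{\BU}{\mathrm{BU}}
\newcommand{\He}{\mathrm{He}}\newcommand{\Pn}{\mathrm{Pn}}\newcommand{\uni}{\mathrm{uni}}
\newcommand{\half}{[\tfrac12]}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cofib}{cofib}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\title{A Madsen--Weiss theorem for connected sums of products of spheres of different dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in all degrees, the stable integral homology of the moduli spaces of connected sums of $S^k\times S^l$ (with a fixed disk), where $k<l\le 2k-3$ and $k+l$ is even.
The answer is built from a Madsen--Tillmann spectrum and from the algebraic and hermitian K-theory of the truncated sphere spectrum $\tau_{<l-k}\Sph$.
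\end{abstract}

\tableofcontents

\section{Introduction}

Given integers $k\le l$, we put $d=k+l$ and consider the manifolds
\[ M_{g,1}=\#_g(S^k\times S^l)\setminus\mathring D^{d}. \]
Cohomology classes of $\BDiff_\partial(M_{g,1})$ are characteristic classes of smooth $M_{g,1}$-bundles with trivialized boundary.
Boundary connected sum with $M_{1,1}$ defines stabilization maps
\[ \BDiff_\partial(M_{g,1})\longrightarrow\BDiff_\partial(M_{g+1,1}), \]
and we denote their colimit by $\BDiff_\partial(M_{\infty,1})$.

For $k=l$, this colimit has the homology of the infinite loop space of a Thom spectrum, by the theorems of Madsen--Weiss \cite{MW} and Galatius--Randal-Williams \cite{GR1,GR2}.
For $k<l\le 2k-3$, Perlmutter \cite{Per} proved that the stabilization maps are homology isomorphisms in a range of degrees growing linearly with $g$, but did not identify the stable value.
The existing calculations are rational.
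Stoll \cite{Sto}, building on Berglund--Madsen \cite{BM}, treated homotopy automorphisms in place of diffeomorphisms, and found the tensor product of $H^*(\GL(\ZZ);\QQ)$ with Lie graph cohomology.
For diffeomorphisms, Ebert--Reinhold \cite{ER} treated $l=k+1$ in degrees up to about $k$, and the program outlined in \cite{Sto} reaches about $2k$.
We determine the stable homology in all degrees and with integer coefficients when $d$ is even.

\begin{introthm}[see Theorem~\ref{thm:main}]\label{A}
Let $k<l\le 2k-3$ be such that $d=k+l$ is even.
Let $\theta$ be the $k$-connected cover of $\mathrm{BO}(d)$, and let $R=\tau_{<l-k}\Sph$.
Then $\BDiff_\partial(M_{\infty,1})^+$ is equivalent to the base point component of the homotopy fiber of a map
\[ \chi\colon\ \Omega^\infty_0\MT\theta\times\BGL(R)^+\longrightarrow\BU(R,\theta)^+ . \]
The same holds for the moduli space $\BDiff^\theta_\partial(M_{\infty,1})$ whenever $\theta$ is pulled back from a map $B'\to\mathrm{BO}(d+1)$ with $B'$ a $k$-connected space of finite type.
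\end{introthm}

We explain the terms.
The ring spectrum $R$ retains the stable stems $\pi_0\Sph,\dots,\pi_{l-k-1}\Sph$.
The spectrum $\MT\theta$ is the Thom spectrum of $-\theta$, and the map to $\Omega^\infty_0\MT\theta$ is the Pontryagin--Thom map.
The map to the K-theory space $\BGL(R)^+$ records the action of diffeomorphisms on the $R$-module $\tau_{<l}(R\wedge M_{g,1})\simeq R^g[k]$.
Finally, $\mathrm U(R,\theta)$ is a stable unitary group of $R$.
It is the colimit of the automorphism groups of non-degenerate hermitian $R$-modules $Q_0\oplus H^{\oplus h}$ with $H$ hyperbolic.
The map $\chi$ is given by algebraic surgery.

\begin{introthm}[see Theorem~\ref{thm:gw}]\label{B}
If $B'$ is $\frac d2$-connected, then $\BU(R,\theta)^+$ is the identity component of the Grothendieck--Witt space of an explicit Poincar\'e structure on perfect $R$-modules.
\end{introthm}

This covers $\BDiff_\partial(M_{\infty,1})$ itself when, for example, $l=k+2$ and $k\equiv 2,4,5,6\pmod 8$.

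\begin{remark*}
Putting $l=k$ in Theorem~\ref{A} gives $R=0$, and the statement becomes the theorem of Galatius--Randal-Williams, which is an input to our proof.
For $l>k$, the failure of their formula is thus measured by the K-theories of $\tau_{<l-k}\Sph$.
Rationally this ring is $\QQ$ for every $l>k$.
This fits with the observation in \cite{Sto} that the rational answer for homotopy automorphisms depends only on $k+l$.
\end{remark*}

Away from the prime $2$ the result becomes more explicit.
Let $K_j(R)^-\subseteq K_j(R)\half$ be the $(-1)$-eigenspace of duality, and recall that $L_i(\ZZ)\half$ is $\ZZ\half$ if $4$ divides $i$ and zero otherwise.

\begin{introcor}[see Section~\ref{sec:odd}]\label{C}
Let $k$ and $l$ be as in Theorem~\ref{A}, and let $j\ge1$.
\begin{enumerate}
\item If $\theta$ is the structure of a framing of $TM\oplus\RR$, there is an exact sequence
\[ 0\to L_{j+d+1}(\ZZ)\half\to\pi_j\big(\BDiff^\theta_\partial(M_{\infty,1})^+\big)\half\to(\pi_{j+d}\Sph\oplus\pi_j\Sph)\half\oplus K_j(R)^-\to0. \]
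\item The image of $\pi_j(\BDiff_\partial(M_{\infty,1})^+)\half\to K_j(R)\half$ contains $K_j(R)^-$.
In particular, the factor $H^*(\GL(\ZZ);\QQ)$ in Stoll's theorem injects into $H^*(\BDiff_\partial(M_{\infty,1});\QQ)$.
\end{enumerate}
\end{introcor}

\paragraph{Sketch of the proof of Theorem~\ref{A}.}
The reduced $R$-chains $cW$ of a $\theta$-manifold $W$ carry a hermitian form.
If $W$ is $(k-1)$-connected with boundary a sphere, algebraic surgery along a suitable map $cW\to R^g[k]$ removes the homology in degrees $k$ and $l$.
Let $\cX_g(Q)$ be the moduli space of such $W$, with such a map, and with an identification of the outcome of the surgery with a fixed $Q$.
The truncation $R$ is chosen so that $\BDiff^\theta_\partial(M_{g,1})$ is a component of $\cX_g(0)$.
The heart of the paper is that $Q$ is invisible in the stable homology.

\begin{introthm}[see Corollary~\ref{cor:sum}]\label{D}
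Let $k<l\le 2k-3$, and let $N$ be a $k$-connected $\theta$-manifold with boundary the standard $S^{d-1}$.
Then boundary connected sum with $N$ is an integral homology equivalence $\cX_\infty(0)\to\cX_\infty(cN)$.
\end{introthm}

We prove this by building $N$ one handle at a time.
Trivial handles of index $l-1$ are treated with two simplicial resolutions.
All other handles of index less than $l$ are reduced to these by manifold calculus.
This requires hermitian maps of $R$-modules to approximate embeddings of such handles well enough, and they do so for the same truncation $R$.

We then take $N$ to contain many copies of $S^{d/2}\times S^{d/2}$.
The space $\cX_\infty(cN)$ is the fiber of a map to $\mathrm B\Aut(cN)$, and the homology of the total space is determined by \cite{GR2}.

\paragraph{Related work and further research.}
Analogs of \cite{GR1,GR2} for odd-dimensional manifolds with moving boundary are due to Botvinnik--Perlmutter \cite{BP} and Lobo Fernandes \cite{Lob}.
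That the defect of the Pontryagin--Thom map should be hermitian in nature is suggested, in odd dimensions, by work of Ebert \cite{Ebe} and Hebestreit--Perlmutter \cite{HP}.

Several of our tools are adapted from elsewhere.
The forms on $cW$ are a truncated variant of the visible forms of Weiss--Williams \cite{WW}, in the language of \cite{CDH1,CDH2}.
The argument of Section~\ref{sec:low} follows the treatment of middle-dimensional handles in \cite{GR2}.
Complexes of disjoint spheres in these dimensions appear in \cite{Per}.
Handle splitting and downward induction are the method of \cite{GW,GK}, and were applied to homology by Weiss \cite{Wei}.

We do not determine the stable homology when $d$ is odd.
Theorem~\ref{D} holds in that case too, but the last section uses \cite{GR2}.
We also do not know whether the connectivity assumption in Theorem~\ref{B} is needed.

\paragraph{Structure of this paper.}
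Section~\ref{sec:prelim} contains conventions and general lemmas.
In Section~\ref{sec:chains} we define hermitian chains and compare embeddings with hermitian maps.
Section~\ref{sec:moduli} proves Theorem~\ref{D}, and Section~\ref{sec:main} deduces the other results.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k<l\le2k-3$ (so that $k\ge4$), $d=k+l$, and $R=\tau_{<l-k}\Sph$.
We work with $\infty$-categories, so all limits, colimits and fibers are homotopical.
Homology has integer coefficients unless stated otherwise.

\subsection{Cubes}

A map is \emph{$m$-connected} if its fibers are $(m-1)$-connected.
A cube is \emph{$m$-cartesian} if the map from its initial vertex to the limit of the others is $m$-connected, and \emph{$m$-cocartesian} is defined dually.
A map of $r$-cubes is regarded as an $(r+1)$-cube.

\begin{lemma}[{\cite[1.6, 1.8, 2.6]{Goo}}]\label{lem:cubes}
Let $X\to Y\to Z$ be maps of cubes of spaces.
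\begin{enumerate}
\item If $X\to Y$ and $Y$ are $m$-cartesian, so is $X$. If $X$ is $m$-cartesian and $Y$ is cartesian, then $X\to Y$ is $m$-cartesian.
\item If $X\to Z$ is an equivalence and $Y\to Z$ is $(m+1)$-cartesian, then $X\to Y$ is $m$-cartesian.
\item Let $X$ be an $r$-cube. Assume that for each non-empty set $T$ of directions the $T$-face containing the final vertex is $\kappa(T)$-cartesian, with $\kappa$ monotone. Then $X$ is $(r-1+\min\sum\kappa(T_\alpha))$-cocartesian, the minimum being over all partitions $\{T_\alpha\}$ of the set of directions.
\end{enumerate}
\end{lemma}

\subsection{Manifolds and embeddings}

We fix $\theta'\colon B'\to\mathrm{BO}(d+1)$ with $B'$ pointed, $k$-connected and of finite type, and let $\theta\colon B\to\mathrm{BO}(d)$ be its pullback.
A \emph{$\theta$-manifold} is a non-empty compact smooth $d$-manifold with a lift of its tangent classifier along $\theta$.
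Cooriented hypersurfaces in $\RR^{d+1}$ have a \emph{standard} $\theta$-structure.
A \emph{$\theta$-embedding} is an embedding with a homotopy of $\theta$-structures.

A $\theta$-manifold is \emph{based} if it comes with a standard disk $D^{d-1}$ in its boundary, and \emph{punctured} if its boundary is identified with that of the standard disk $D=D^d$.
Punctured manifolds are based.
We write $\Emb^\theta(V,W)$ for the space of based $\theta$-embeddings, and $\bs$ for boundary connected sum.

\begin{notation}
Let $U\subset D$ be the standard based copy of $S^{k-1}\times D^{l+1}$.
Ambient surgery in $\RR^{d+1}$ replaces it by $U^+=D^k\times S^l$, which as a $\theta$-manifold is the standard $S^l\times D^k\subset D$.
This turns $D$ into $M_{1,1}$ and so defines a $\theta$-structure on $M_{g,1}$.
We let $\BDiff^\theta_\partial(M_{g,1})$ be its component in the moduli space of punctured $\theta$-manifolds.
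We write $U_p$ and $U_p^+$ for the $p$-fold boundary connected sums, and $V_r\subset D$ for the $r$-fold boundary connected sum of the standard $S^{l-1}\times D^{k+1}$.
\end{notation}

If $\theta$ is the $k$-connected cover, then $\BDiff^\theta_\partial(M_{g,1})\simeq\BDiff_\partial(M_{g,1})$ by obstruction theory.

\begin{theorem}[{Goodwillie--Klein \cite[Theorems B and E]{GK}}]\label{thm:GK}
Let $H_1,\dots,H_r$ be handles of indices $j_1,\dots,j_r$ whose attaching regions are disjointly embedded in the boundary of a $d$-manifold $W$.
\begin{enumerate}
\item For $r\ge2$, the cube $T\mapsto\Emb_\partial(\coprod_{i\in T}H_i,W)$ is $(3-d+\sum_i(d-j_i-2))$-cartesian.
\item If $H_2$ is embedded in $W$, the square formed by the spaces of embeddings and of maps of $H_1$ into $W\setminus H_2$ and into $W$ is $(2d-2j_1-j_2-3)$-cartesian.
\end{enumerate}
\end{theorem}

The second part goes back to Hatcher--Quinn \cite{HQ}.
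The first also holds for $\theta$-embeddings, because homotopies of $\theta$-structures on different handles are independent of each other.

\begin{lemma}\label{lem:gp}
Let $W$ be a $(k-1)$-connected based $\theta$-manifold.
Then $\Emb^\theta(U,W)$ is connected.
Moreover, any $\theta$-embedding of the attaching region of a $k$-handle into $\partial W$ extends to a $\theta$-embedding of the handle into $W$.
\end{lemma}

\begin{proof}
The map $W\to B$ is $k$-connected, so both claims hold for $\theta$-immersions by Smale--Hirsch theory.
As $2k<d$, general position finishes the proof.
\end{proof}

\begin{lemma}\label{lem:spheres}
Let $a_0,\dots,a_m\in\pi_k(M_{m+1,1})$ and $b_0,\dots,b_m\in\pi_l(M_{m+1,1})$ be the standard spheres.
For any $\alpha_1,\dots,\alpha_m\in\pi_l(S^k)$, the class $b_0+\sum_{i\ge1}a_i\circ\alpha_i$ is represented by a $\theta$-embedding of $U^+$.
\end{lemma}

\begin{proof}
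Disjoint $\theta$-embeddings of $U^+$ can be tubed together.
So it suffices to represent any $\alpha\in\pi_l(S^k)$ inside the standard $S^k\times D^l\subset\RR^d$.
By Freudenthal's theorem, $\alpha$ is the double of a smooth map $(D^l,S^{l-1})\to(D^k,S^{k-1})$.
The graph of this map is a neat disk in $D^k\times D^l$ with boundary in $S^{k-1}\times D^l$.
We frame it and double it along $S^{k-1}\times D^l$, which gives an embedding $S^l\times D^k\to S^k\times D^l$ representing $\alpha$.

As embeddings into $\RR^d$, both this one and the standard one commute with reflections, and we may assume that they have the same orientation.
The difference of their derivatives is therefore the double of a map $(D^l,S^{l-1})\to(\mathrm{SO}(d),\mathrm{SO}(d-1))$.
It is nullhomotopic because $\pi_l(S^{d-1})=0$.
\end{proof}

\subsection{A criterion for contractibility}

Let $K$ be a contravariant functor from non-empty finite subsets of $\NN$ to spaces.
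A \emph{vertex at position $t$} is an element of $\pi_0K(\{t\})$.

\begin{lemma}\label{lem:fill}
Suppose that $K$ has a vertex, and that certain finite sets of vertices with distinct positions are called admissible.
Assume that single vertices and subsets of admissible sets are admissible, and that the following hold.
\begin{enumerate}
\item For $|T|\ge2$, the components of $\lim_{\emptyset\ne S\subsetneq T}K(S)$ hit by $K(T)$ are those with admissible vertex set.
\item For any vertices $x_1,\dots,x_m$ there are vertices $x'_1,\dots,x'_m,z$, at increasing positions beyond those of the $x_i$, with the following property. Whenever $\{x_i\}_{i\in I}$ is admissible, so are $\{x_i,x_i'\}_{i\in I}$ and $\{x'_i\}_{i\in I}\cup\{z\}$.
\end{enumerate}
Then $\colim K$ is contractible.
\end{lemma}

\begin{proof}
Model $K$ by a Reedy fibrant diagram of simplicial sets.
The colimit is the realization of the semi-simplicial object $[p]\mapsto\coprod_{|T|=p+1}K(T)$.
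It is enough to show that the semi-simplicial set $X$ obtained in each simplicial degree is contractible.
By (1), every boundary of a simplex in $X$ with admissible vertex set has a filler.

Let $L\subseteq X$ be finite, and list its vertices $x_1,\dots,x_m$ by position.
By (2) and induction on skeleta, the inclusion of $L$ extends over the standard triangulation of $L\times[0,1]$, with vertices $x_i'$ at the far end.
It then extends over the cone on that end, with apex $z$.
Thus the inclusion is nullhomotopic.
\end{proof}

\subsection{Hermitian modules}

For $X\in\Perf(R)$ we write $H_*(X)=\pi_*(\ZZ\otimes_RX)$ and $X^\vee$ for the dual.
Homology detects equivalences and connectivity.
We call $X$ \emph{free of weight $a$} if $X\simeq R^g[a]$ for some $g$.
Such a module is $(l-1)$-truncated if $a=k$, and $l$-truncated if $a=k+1$.

Let $\F\colon\Perf(R)\to\mathrm{Sp}$ be a reduced $2$-excisive functor with symmetric cross effect $\Sigma^{-d}X\otimes_RX'$.
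Precomposed with $X\mapsto X^\vee$, this is a Poincar\'e structure in the sense of \cite{CDH1}.
Let $\He$ be the $\infty$-category of pairs $(X,q)$ with $q\in\Omega^\infty\F(X)$.
A morphism $(X,q)\to(X',q')$ is a module map $f$ with a path $f_*q\simeq q'$.
An object is \emph{Poincar\'e} if $q$ induces an equivalence $X^\vee[d]\to X$, and $\Pn$ is the space of Poincar\'e objects.
A cospan $X\to Y\leftarrow Q$ in $\He$ with Poincar\'e ends is a \emph{cobordism} if the induced map $(Y/Q)^\vee[d]\to\fib(X\to Y)$ is an equivalence.

\begin{theorem}[{Algebraic surgery \cite[\S2.4]{CDH2}}]\label{thm:surgery}
Sending a cobordism to the map $f\colon X\to A=Y/Q$ identifies the space of cobordisms with the space of tuples consisting of a Poincar\'e object $(X,q)$, a module map $f\colon X\to A$, and a nullhomotopy of $f_*q$.
\end{theorem}

We call $Q$ the \emph{outcome} of the surgery.

\subsection{Polynomial coefficients}

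Let $\GL_g(R)=\Aut_R(R^g)$, and let $\SL_g(R)$ be the union of its components over $\SL_g(\ZZ)$.
For $S\subseteq\{1,\dots,m\}$, let $p_S$ be the corresponding projector of $A^{\oplus m}$.
A functor $G$ from finitely generated free abelian groups to abelian groups is \emph{polynomial} if $\sum_S(-1)^{|S|}G(p_S)=0$ for some $m$ and all $A$.
For discrete rings, the vanishing below is a theorem of Betley \cite{Bet}.
The use of cross effects is an idea of Scorichenko \cite{Sco}.

\begin{lemma}\label{lem:betley}
If $G$ is polynomial and $G(0)=0$, then $\colim_gH_i(\BSL_g(R);G(\ZZ^g))=0$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $i$.
Take $m\ge2$ as in the definition, and let $\delta\colon\BSL_g(R)\to\BSL_{mg}(R)$ be given by tensoring with $R^m$.
Let $\Delta_S\colon\ZZ^g\to\ZZ^{mg}$ be the diagonal followed by $p_S$.
The maps $\Delta_S$ with $S\ne\emptyset$ differ by elements of $\SL_m(\ZZ)$, and these give self-homotopies of $\delta$.
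So all the pairs $(\delta,G(\Delta_S))$ with $S\neq\emptyset$ induce the same map $\iota$ on $H_i$.
Since $\sum_S(-1)^{|S|}G(\Delta_S)=0$ and $G(\Delta_\emptyset)=0$, we get $\iota=0$.

Taking $S=\{1\}$, we factor $\iota$ as
\[ H_i(\BSL_g(R);G)\to H_i(\BSL_g(R)\times\BSL_{(m-1)g}(R);G\boxtimes\ZZ)\to H_i(\BSL_{mg}(R);G). \]
The first map differs from the inclusion of the first factor by a map into the kernel of the projection to that factor.
By the K\"unneth theorem and induction, this kernel vanishes after stabilizing the first factor.
Block sum commutes with stabilization up to conjugation, so $\iota$ induces the identity of the colimit.
\end{proof}

\section{Hermitian chains}\label{sec:chains}

We attach a hermitian $R$-module to each $\theta$-manifold and show that hermitian maps approximate embeddings.

\subsection{The form of a manifold}

Let $\mathbf T=\Sigma^d\MT\theta$.
Since $B$ is $k$-connected and $l-k\le k$, we have $\tau_{<l-k}\mathbf T\simeq R$.
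The resulting map $u\colon\mathbf T\to R$ orients $\theta$ and gives a Thom equivalence $R\otimes\mathbf T\simeq R\wedge B_+$.

The exact functor $X\mapsto(X\otimes_RX)^{tC_2}$ has the form $X\otimes_RR^{tC_2}$ for an $R$-module structure on $R^{tC_2}$.
For an $R$-module $\Lambda$ over $R^{tC_2}$, put
\[ \F_\Lambda(X)=(X\otimes_RX)^{hC_2}\times_{(X\otimes_RX)^{tC_2}}(X\otimes_R\Lambda). \]

\begin{definition}
Let $\Lambda_0=R\otimes\mathbf T$.
It maps to $R^{tC_2}$ by the $R$-linear extension of $\mathbf T\to R\to R^{hC_2}\to R^{tC_2}$.
Let $\Lambda_1\simeq R\wedge B$ be the fiber of the $R$-linear extension $\Lambda_0\to R$ of $u$.
We set
\[ \Phi=\fib(\Lambda_1\to R^{tC_2}),\qquad\Lambda=\cofib(\tau_{>l}\Phi\to\Lambda_1),\qquad\F=\Sigma^{-d}\F_\Lambda. \]
From now on $\He$ and $\Pn$ refer to this $\F$.
\end{definition}

\begin{lemma}\label{lem:trunc}
Let $X$ and $X'$ be free of weights $k$ and $k+1$.
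Then $\Omega^\infty\F(X)$ is discrete, $\Omega^\infty\F(X\oplus X')$ is $1$-truncated, and $\pi_1\F(X\oplus X')\cong\pi_1\F(X')$.
\end{lemma}

\begin{proof}
There is a fiber sequence $X\otimes_R\tau_{\le l}\Phi\to\F_\Lambda(X)\to(X\otimes_RX)^{hC_2}$.
Its outer terms are $d$-truncated, and for $X'$ they are $(d+1)$-truncated.
The cross term $X\otimes_RX'$ is $d$-truncated.
\end{proof}

By construction we have a map $\mathbf T\to\F_{\Lambda_0}(R)$.
It assembles to a natural map $\mathbf T\wedge K\to\F_{\Lambda_0}(R\wedge K)$ for finite pointed spaces $K$, whose component in $(R\wedge K\wedge K)^{hC_2}$ is given by $u$ and the diagonal of $K$.

\begin{definition}
A $\theta$-manifold $V$ has a Pontryagin--Thom class $\Sph^d\to\mathbf T\wedge V/\partial V$.
Applying $u$ gives the fundamental class $[V]$, and we put
\[ cV=\cofib\big([V]\colon R[d]\to R\wedge V/\partial V\big). \]
The Pontryagin--Thom class maps to a point of $\Omega^{\infty+d}\F_{\Lambda_0}(cV)$.
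Its image in $\Omega^{\infty+d}cV$ is that of $[V]$, and so is canonically null.
The point therefore lifts to $\F_{\Lambda_1}(cV)$, and we let $q_V\in\Omega^\infty\F(cV)$ be the image of the lift.
\end{definition}

Pontryagin--Thom classes are natural for collapse maps.
Hence $V\mapsto(cV,q_V)$ is a contravariant functor from $\theta$-manifolds and $\theta$-embeddings to $\He$.
We write $e^*\colon cW\to cV$ for the effect of $e\colon V\to W$.
We will use the following immediate properties.
\begin{itemize}
\item We have $cD=0$, and $c(V\bs V')$ is the orthogonal sum of $cV$ and $cV'$.
\item Attaching a $j$-handle $H$ gives a fiber sequence $R[d-j]\to c(V\cup H)\to cV$. Disjointly attached handles give strongly cartesian cubes. In particular $cV_r\simeq R^r[k+1]$ and $cU^+_p\simeq R^p[k]$.
\item If $W$ is punctured, then $cW\simeq R\wedge W$, and it is Poincar\'e by Poincar\'e duality.
\end{itemize}

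\subsection{Embeddings and hermitian maps}

\begin{definition}
A based $\theta$-manifold is \emph{small} if it is built from $D$ by attaching handles of index less than $l$.
A \emph{configuration} $\Gamma=(N;H_1,\dots,H_r)$ of size $r\ge1$ is a small $N$ with disjointly attached $\theta$-handles $H_i$ of indices $j_i<l$.
We put $\delta(\Gamma)=\sum_i(l-1-j_i)$.
A contravariant functor $E$ of based $\theta$-manifolds gives an $r$-cube $E(\Gamma)\colon T\mapsto E(N\cup\bigcup_{i\in T}H_i)$.
\end{definition}

We simplify configurations by two moves.
\begin{itemize}
\item[(M1)] Suppose that $N=N'\cup H'$ with $H'$ a handle disjoint from the $H_i$. Let $\Gamma'=(N';H_1,\dots,H_r)$. Then $E(\Gamma)\to E(\Gamma')$ is the cube of the configuration $(N';H',H_1,\dots,H_r)$, which has size $r+1$ and $\delta\ge\delta(\Gamma)$.
\item[(M2)] Suppose that $j_1>0$. Cut $H_1$ along two parallel hyperplanes into a $(j_1-1)$-handle $H_0$ and two $j_1$-handles $H_\pm$. The inclusions $N\subset N\cup H_0\cup H_\pm$ are isotopy equivalences. Put
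\[ \Gamma_+=(N\cup H_0;H_+,H_2,\dots,H_r),\qquad\Gamma_0=(N;H_0,H_2,\dots,H_r). \]
Then $\Gamma$ is equivalent to $(N\cup H_0\cup H_-;H_+,H_2,\dots,H_r)$, which (M1) relates to $\Gamma_+$. Viewed as maps of $(r-1)$-cubes, $E(\Gamma_+)$ and $E(\Gamma_0)$ compose to an equivalence. We have $\delta(\Gamma_0)=\delta(\Gamma)+1$.
\end{itemize}
Using first (M2) and then (M1) repeatedly, every configuration is reduced to $D$ with $r$ handles of index $0$.

\begin{proposition}\label{prop:estimate}
Let $W$ be a $(k-1)$-connected punctured $\theta$-manifold with $H_k(W)$ free and non-zero.
For every configuration $\Gamma$ of size $r$, the map of cubes
\[ \Emb^\theta(\Gamma,W)\longrightarrow\Map_{\He}(cW,c\Gamma) \]
is $(\lceil r/2\rceil+\delta(\Gamma))$-cartesian.
\end{proposition}

\begin{proof}
Let $r\ge3$.
The target is cartesian since $\F$ is $2$-excisive.
By Theorem~\ref{thm:GK}, the source is $(2k-l+(r-3)(k-1)+\delta(\Gamma))$-cartesian, which suffices.
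For $r=2$, and then for $r=1$, the two moves and Lemma~\ref{lem:cubes}(1,2) reduce the claim to handles of index $0$ on $D$.

\emph{One point.}
We need the map to be $l$-connected for $V_b=D\sqcup D_b$, where $D_b$ is the $\theta$-disk corresponding to $b\in B$.
The fundamental class of $D_b$ identifies $cV_b$ with $R[d]$.
Letting $b$ vary, our map is the map on vertical fibers of a square
\[ \begin{array}{ccc} W&\longrightarrow&\Map_R(cW,R[d])\simeq\Omega^\infty(R\wedge W)\\ \downarrow&&\downarrow\\ B&\longrightarrow&\Omega^\infty\F(R[d]) \end{array} \]
in which the bottom map is $b\mapsto q_{V_b}$.
By Atiyah duality the top map is the Hurewicz map.
It is $l$-connected, because $W\to\Omega^\infty\Sigma^\infty W$ is $(2k-1)$-connected and $\Sph\to R$ is $(l-k)$-connected.

The linear part of $q_{V_b}$ in $\Lambda_0\simeq R\wedge B_+$ is the class of $b$ minus that of the base point.
Thus the composite $B\to\Omega^\infty\F(R[d])\to\Omega^\infty\Lambda$ is the Hurewicz map $B\to\Omega^\infty(R\wedge B)$ followed by $\Lambda_1\to\Lambda$.
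Both of these are $(l+1)$-connected.
The map $\F(R[d])\to\Lambda$ has fiber $\Sigma^{-d}R[2d]_{hC_2}$, so it is $d$-connected.
Hence the bottom map is $(l+1)$-connected, and the claim follows.

\emph{Two points.}
We need the map on total fibers to be $(2l-1)$-connected.
Its source is $Y=\fib(W\setminus\mathrm{pt}\to W)$, the fiber of $\mathrm{Conf}_2(W)\to W\times W$.
The cross effect of $\F$ on $(R[d],R[d])$ is $R[d]$, so its target is $\Omega^\infty R[d-1]$.

Let $m$ be the degree of the composite $S^{d-1}\to Y\to\Omega^\infty R[d-1]$, where the first map is the linking sphere.
The map on total fibers comes from a nullhomotopy on $\mathrm{Conf}_2(W)$ of
\[ W\times W\to\Omega^\infty R[d],\qquad(x,y)\mapsto(x^*\otimes y^*)(q_W). \]
So the class of this map in $H^d(W\times W)$ is $m$ times the image of a generator of $H^d(W\times W,\mathrm{Conf}_2(W))\cong\ZZ$.
Its component in $H^k(W)\otimes H^l(W)$ is the intersection pairing, which is unimodular.
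Therefore $m=\pm1$, and $S^{d-1}\to\Omega^\infty R[d-1]$ is an isomorphism on $\pi_i$ for $i\le2l-2$.

Finally, $\widetilde H_i(Y)\cong H_{i-d+1}(\Omega W)$, so $S^{d-1}\to Y$ is $(d+k-3)$-connected, and $d+k-3\ge2l-2$.
Hence $Y\to\Omega^\infty R[d-1]$ is an isomorphism on $\pi_i$ for $i\le2l-2$.
The target has $\pi_{2l-1}=0$, so the map is $(2l-1)$-connected.
\end{proof}

\section{Moduli spaces with prescribed surgery outcome}\label{sec:moduli}

This section proves Theorem~\ref{D}, by way of a statement about embedded handlebodies.

\subsection{The moduli spaces}

\begin{definition}
Let $\cY_g$ be the moduli space of triples $(W,A,f)$, where
\begin{itemize}
\item $W$ is a $(k-1)$-connected punctured $\theta$-manifold,
\item $A$ is free of weight $k$ and rank $g$,
\item $f\colon cW\to A$ is an isomorphism on $H_k$, and $f_*q_W$ is nullhomotopic.
\end{itemize}
The nullhomotopy is unique by Lemma~\ref{lem:trunc}, so the outcome of surgery is a map $\chi\colon\cY_g\to\Pn$.
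We let $\cX_g(Q)$ be its fiber over $Q$.
\end{definition}

The values of $\chi$ have homology in degrees strictly between $k$ and $l$, and we only consider such $Q$.
By Theorem~\ref{thm:surgery}, a point of $\cX_g(Q)$ is a manifold $W$ as above with a cospan
\begin{equation}\label{eq:cospan} cW\xrightarrow{\ \rho\ }Y\xleftarrow{\ \iota\ }Q \end{equation}
in $\He$ such that $A=Y/Q$ is free of weight $k$ and rank $g$, and $\rho$ is $l$-connected.
Such a cospan is automatically a cobordism.
Indeed, $\fib(\rho)$ has only the homology $H_l(W)$, and $A^\vee[d]\to\fib(\rho)\to cW$ is dual to $f$, hence an isomorphism on $H_l$.

Taking sums with a point of $\cX_{g'}(Q')$ defines a map $\cX_g(Q)\to\cX_{g+g'}(Q\oplus Q')$.
For the cospan $cM_{1,1}\to c(D\setminus U)\leftarrow cD=0$, this is the \emph{stabilization map} $s\colon\cX_g(Q)\to\cX_{g+1}(Q)$.
We write $\cX_\infty(Q)$ for the colimit.
A map commuting with $s$ is a \emph{stable equivalence} if it induces an isomorphism on the homology of the colimits.

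\begin{lemma}\label{lem:zero}
The space $\BDiff^\theta_\partial(M_{g,1})$ is a component of $\cX_g(0)$.
\end{lemma}

\begin{proof}
If $Q=0$, then $f=\rho$ is an $l$-connected map to an $(l-1)$-truncated module.
So it is the truncation $cW\to\tau_{<l}cW$, and is determined by $W$.
\end{proof}

\begin{definition}
Let $V$ be a based $\theta$-manifold and $\varphi\colon Q\to cV$ a morphism of $\He$.
Let $\cX_g(Q;V,\varphi)$ be the space of points \eqref{eq:cospan} of $\cX_g(Q)$ together with $e\in\Emb^\theta(V,W)$, a morphism $\gamma\colon Y\to cV$, and homotopies $\gamma\rho\simeq e^*$ and $\gamma\iota\simeq\varphi$, all in $\He$.
\end{definition}

These spaces are contravariant in $V$.
They have compatible stabilization maps, which extend $\gamma$ by zero.

\begin{theorem}\label{thm:handles}
For every small $V$ and every $\varphi$, the map $\cX_g(Q;V,\varphi)\to\cX_g(Q)$ is a stable equivalence.
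\end{theorem}

We fix $Q$ for the proof.
For $V\subset D$, we write $\cX_g[V]$ for $\cX_g(Q;V,\varphi)$ with $\varphi$ the composite $Q\to0=cD\to cV$.

\subsection{Spheres of dimension $k-1$}\label{sec:low}

We fix $r$ in this subsection and the next.
For a based $\theta$-manifold $U'$, let $\cZ_g(U')$ be the space of points of $\cX_g[V_r]$ together with an extension of $e$ to a $\theta$-embedding of $V_r\bs U'$.
No algebraic data is attached to $U'$.

Surgery defines a map $\beta\colon\cZ_g(U\bs U')\to\cZ_{g+1}(U')$ as follows.
Put $W^\circ=\overline{W\setminus U}$ and $W^+=W^\circ\cup U^+$.
The collapse maps $cW\to cW^\circ\leftarrow cW^+$ have fibers $R[k-1]$ and $R[l]$.
We replace \eqref{eq:cospan} by
\begin{equation}\label{eq:plus} cW^+\longrightarrow Y^+=cW^\circ\sqcup_{cW}Y\longleftarrow Q. \end{equation}
The first map is $l$-connected, and $Y^+/Q$ is free of weight $k$ and rank $g+1$.
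The morphisms $\gamma$ and $cW^\circ\to cV_r$ glue to a morphism $Y^+\to cV_r$.

Let $\alpha\colon\cZ_g(U')\to\cZ_g(U\bs U')$ insert a standard $U$ in a collar of the boundary.
It is a section of the forgetful map, and $\beta\alpha\simeq s$.

\begin{proposition}\label{prop:low}
For all $p$, the map $\beta^p\colon\cZ_g(U_p)\to\cX_{g+p}[V_r]$ is a stable equivalence.
\end{proposition}

\begin{proof}
It is enough to show that $\alpha\colon\cZ_g(U_p)\to\cZ_g(U\bs U_p)$ is surjective on stable homology.
For then $\alpha$ is a stable equivalence, and so is $\beta$.

Write $U=S^{k-1}\times D^l\times[0,1]$ and choose disjoint disks $D^l_t\subset D^l$ for $t\in\NN$.
For finite $T\subset\NN$, let $U^T\subset D$ be the union of $U$ with parallel $k$-handles attached along $S^{k-1}\times D^l_t\times\{0\}$, for $t\in T$.
Put $Z_g(T)=\cZ_g(U^T\bs U_p)$.
We claim that
\[ \colim_{T\ne\emptyset}Z_g(T)\longrightarrow Z_g(\emptyset) \]
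is an equivalence.
Its fiber is the colimit of the spaces $K(T)$ of $\theta$-embeddings of the handles into the complement of $V_r\bs U\bs U_p$.
This complement is $(k-1)$-connected, so there are vertices at all positions by Lemma~\ref{lem:gp}.
The cubes of at least two $k$-handles are $0$-cartesian by Theorem~\ref{thm:GK}.
So Lemma~\ref{lem:fill} applies, with every set of vertices at distinct positions admissible.

Cutting $[0,1]$ in half gives $\theta$-embeddings $j\colon U\bs U^T\to U^T$, natural in $T$, that are isotopy equivalences on the second summand.
Let $\sigma=\beta j^*\colon Z_g(T)\to Z_{g+1}(T)$.
It is natural in $T$ and commutes with $s$.

Suppose that $T\ne\emptyset$.
Then $\partial U^T$ is a connected sum of copies of $S^k\times S^{l-1}$.
So the complement of the second summand, which is a collar, is $(k-1)$-connected.
By Lemma~\ref{lem:gp} we can isotope the first summand within this collar to a standard $U$ near the base disk.
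Hence $\sigma\simeq s$ on $Z_g(T)$.
It follows that $\sigma$ is a stable equivalence for all $T\ne\emptyset$, and therefore also for $T=\emptyset$.

For $T=\emptyset$, surgery on the first summand turns $U$ into a copy of $S^l\times D^k$.
By Lemma~\ref{lem:gp} the second summand can be isotoped within it to a standard $U$ near the base disk.
So $\sigma$ factors through $\alpha$, which is thus surjective on stable homology.
\end{proof}

\subsection{Spheres of dimension $l$}

Let $V\subset D$ be such that $cV$ is a sum of free modules of weights $k$ and $k+1$.
Let $\cL_g(V)$ be the space of $(W,A,f)\in\cY_g$ together with $e\in\Emb^\theta(V,W)$, a module map $\gamma\colon A\to cV$, and a homotopy $\gamma f\simeq e^*$ of module maps.
Such a point determines a loop
\[ o\colon\quad0\simeq q_V\simeq(e^*)_*q_W\simeq\gamma_*f_*q_W\simeq0 \]
in $\Omega^\infty\F(cV)$, where the first path comes from $V\subset D$.

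\begin{lemma}\label{lem:linear}
The space $\cX_g[V]$ is the union of those components of the fiber of $\chi\colon\cL_g(V)\to\Pn$ over $Q$ on which $o\in\pi_1\F(cV)$ vanishes.
For $V=V_r\bs U_p^+$, this condition depends only on the restriction to $V_r$.
\end{lemma}

\begin{proof}
A morphism $Y\to cV$ of $\He$ under $Q$ is the same as a module map under $Q$, that is, a module map $A\to cV$.
A lift of the homotopy $\gamma f\simeq e^*$ to $\He$ is a nullhomotopy of $o$.
Now apply Lemma~\ref{lem:trunc}.
\end{proof}

A superscript $\uni$ will denote the components on which $e_*\colon H_l(V)\to H_l(W)$ is split injective.

\begin{proposition}\label{prop:high}
The map $\cX_g[V_r\bs U_p^+]^\uni\to\cX_g[V_r]$ is a stable equivalence.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:low}, it suffices to lift $\beta^p$ to an equivalence
\[ \cZ_g(U_p)\simeq\cX_{g+p}[V_r\bs U_p^+]^\uni \]
commuting with $s$.
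Let $\mathcal A$ be the space of points of $\cL_g(V_r)$ with an extension of $e$ to $V_r\bs U_p$, and let $\mathcal B=\cL_{g+p}(V_r\bs U_p^+)^\uni$.
We first show that $\mathcal A\simeq\mathcal B$.

By isotopy extension, the geometric data in either space is the common complement $W^\circ$ of $U_p\subset W$ and $U_p^+\subset W^+$, with $V_r$ embedded in it.
There is a cofiber sequence
\[ cW\to cW^\circ\xrightarrow{\ \partial\ }R^p[k]. \]
The restriction of $\partial$ to $cW^+$ is the collapse map to $cU_p^+$, up to a fixed equivalence $cU_p^+\simeq R^p[k]$.
To see this, factor $\partial$ through the collapse onto a collar of $\partial U_p$, and move this collar into $U_p^+$.

The algebraic data in $\mathcal A$ is $f\colon cW\to A$ and a map $A\to cV_r$ under $cW$.
Passing to the pushout $A^+=A\sqcup_{cW}cW^\circ$, this is equivalent to
\begin{equation}\label{eq:middle} cW^\circ\to A^+\quad\text{and a map}\quad A^+\to cV_r\oplus R^p[k]\quad\text{under }cW^\circ. \end{equation}
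The inverse construction takes the fiber of $A^+\to R^p[k]$.

The algebraic data in $\mathcal B$ is \eqref{eq:middle} with $cW^+$ in place of $cW^\circ$.
Now $cW^\circ$ is obtained from $cW^+$ by attaching $(l+1)$-cells.
Since $A^+$ is $(l-1)$-truncated, maps to it extend uniquely over these cells.
Since $cV_r\oplus R^p[k]$ is $l$-truncated, homotopies between maps to it extend uniquely.
So the two sets of data agree.

The conditions on the data correspond as well.
The manifolds $W$, $W^\circ$ and $W^+$ have the same fundamental group.
The exact sequence
\[ 0\to H_k(W)\to H_k(W^+)\to\ZZ^p\to H_{k-1}(W)\to H_{k-1}(W^+)\to0 \]
matches the conditions on connectivity, on $H_k$, and on split injectivity.
The image of the form vanishes in $\pi_0\F(A)$ if and only if it does in $\pi_0\F(A^+)$, because $A\to A^+$ is split injective.
Hence $\mathcal A\simeq\mathcal B$.

This equivalence lies over $\Pn$, by \eqref{eq:plus} and Theorem~\ref{thm:surgery}.
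It preserves $o\in\pi_1\F(cV_r)$, which on both sides can be computed from \eqref{eq:middle}.
We conclude by Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Spheres of dimension $l-1$}

\begin{proposition}\label{prop:base}
The map $\cX_g[V_{r+1}]\to\cX_g[V_r]$ is a stable equivalence.
\end{proposition}

\begin{proof}
For finite $T\subset\NN$, let $V^T\subset D$ be the union of $V_{r+1}$ with parallel $l$-handles $h_t$, $t\in T$, attached along parallel copies of the last $(l-1)$-sphere.
For $T\ne\emptyset$ we have $V^T\cong V_r\bs U^+_{|T|-1}$.
By Proposition~\ref{prop:high}, the composite
\[ \colim_{T\ne\emptyset}\cX_\infty[V^T]^\uni\longrightarrow\cX_\infty[V_{r+1}]\longrightarrow\cX_\infty[V_r] \]
is a homology equivalence.
We show that the first map is an equivalence.

Fix a point of $\cX_g[V_{r+1}]$.
Let $K(T)$ be the colimit, over its stabilizations, of the fibers of $\cX_g[V^T]\to\cX_g[V_{r+1}]$.
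We must prove that $\colim_TK(T)^\uni$ is contractible.
By Lemma~\ref{lem:linear}, these fibers can be computed using $\cL_g$, where the algebraic data for different handles are independent.
Thus $K(T)\to\prod_{t\in T}K(\{t\})$ is a base change of
\[ \Emb_\partial\big(\textstyle\coprod_th_t,W_0\big)\longrightarrow\prod_t\Emb_\partial(h_t,W_0), \]
where $W_0$ is the stabilized complement of $V_{r+1}$.

Call two vertices $x,y$ at different positions \emph{adjacent} if their handles can be made disjoint by isotopies.
The space $W_0$ arises from $W_0\setminus y$ by attaching a $k$-cell.
Let $\lambda(x,y)\in\pi_l(S^k)$ be the image of the core of $x$ under the map collapsing $W_0\setminus y$.
The space $W_0\setminus y$ is $(k-2)$-connected and $l\le2k-3$.
So $\pi_l(W_0,W_0\setminus y)\cong\pi_l(S^k)$ by the Blakers--Massey theorem.
By Theorem~\ref{thm:GK}(2), the vertices are therefore adjacent if and only if $\lambda(x,y)=0$.

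The cores of the vertices have classes $[x]\in H_l(W,V_{r+1})$, whose differences lie in $H_l(W)$.
Call $\{x_0,\dots,x_p\}$ \emph{admissible} if its members are pairwise adjacent and the differences $[x_i]-[x_0]$, $i\ge1$, form a basis of a direct summand.
Cubes of at least three $l$-handles are $0$-cartesian by Theorem~\ref{thm:GK}(1), since $2k-l-3\ge0$.
So $K^\uni$ satisfies condition (1) of Lemma~\ref{lem:fill}.

For condition (2), let $x_1,\dots,x_m$ be represented in some $W$, and pass to $W\bs M_{m+1,1}$.
Let $x$ be one of these vertices, at position $t$, and let $\Sigma\colon U^+\to M_{m+1,1}$ be a $\theta$-embedding.
The map $\Sigma^*\colon cM_{m+1,1}\to R[k]$ factors uniquely through $\tau_{<l}cM_{m+1,1}$.
Hence $x$ and $\Sigma$ give a point of $\cL_{g+m+1}(V^{\{t\}}\bs U^+)$.
For $t'\ne t$, sliding $h_{t'}$ over $h_t$ identifies $V^{\{t\}}\bs U^+$ with $V^{\{t,t'\}}$.
We get a point of $K(\{t,t'\})$, and denote its second vertex by $x\#\Sigma$.

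The core of $x\#\Sigma$ is a parallel copy of the core of $x$, tubed to $\Sigma$, with its boundary moved from $t$ to $t'$ along an annulus $S^{l-1}\times(\text{arc})$ near $\partial V_{r+1}$.
By general position, the arcs and tubes can be chosen to miss each other and the finitely many other handles under consideration.

In the notation of Lemma~\ref{lem:spheres}, put $x_i'=x_i\#b_i$, at new increasing positions.
Then $x_i'$ is adjacent to $x_i$.
If $x_i$ is adjacent to $x_j$, then $x_i'$ is adjacent to $x_j$ and to $x_j'$, because the $b_i$ are disjoint.

Finally put $z=x_1\#\Sigma$, at a still larger position, with $\Sigma$ in the class $b_0+\sum a_i\circ\alpha_i$.
The collapse map of $x_i'$ has degree $\pm1$ on $a_i$, and is null on the other $a_j$ and on $b_0$.
So $\lambda(z,x_i')=\lambda_i\pm\alpha_i$ with $\lambda_i$ independent of the $\alpha_j$.
We choose the $\alpha_i$ so that all of these vanish.
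Since $[x_i']=[x_i]+b_i$ and $[z]=[x_1]+b_0$, the sets in condition (2) are admissible.
\end{proof}

\subsection{Arbitrary handles}

\begin{proof}[Proof of Theorem~\ref{thm:handles}]
We consider configurations $\Gamma$ equipped with a morphism $\varphi$ from $Q$ to $c(N\cup H_1\cup\dots\cup H_r)$.
Let $C(\Gamma)$ be the total fiber of the cube of chain complexes $C_*(\cX_\infty(Q;\Gamma,\varphi))$, and put
\[ h_m(\Gamma)=H_{m+\delta(\Gamma)}(C(\Gamma)). \]
We show that all these groups vanish.
For size $1$ this says that forgetting a handle is a stable equivalence, which implies the theorem.

\emph{First, $h_m(\Gamma)=0$ for $m<\lceil r/2\rceil$.}
Over a point \eqref{eq:cospan} with $g\ge1$, the fiber of $\cX_g(Q;V,\varphi)$ is
\[ E(V)=\Emb^\theta(V,W)\times_{\Map_\He(cW,cV)}L(V), \]
where $L(V)$ is the space of module maps $Y\to cV$ extending $\varphi$.
The functor $L$ takes configurations of size at least $2$ to cartesian cubes.
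It takes a $j$-handle to an $(l-j)$-connected map, with fibers $\Omega^\infty R^g[l-j]$.
By Proposition~\ref{prop:estimate}, the cube $E(\Gamma)$ is thus $(\lceil r/2\rceil+\delta(\Gamma))$-cartesian, and the same bound applies to its faces.
By Lemma~\ref{lem:cubes}(3), it is $(r-1+\lceil r/2\rceil+\delta(\Gamma))$-cocartesian.
Colimits preserve this property, so the cube $\cX_\infty(Q;\Gamma,\varphi)$ has it too.
The total cofiber of its chains is $C(\Gamma)[r]$, and the claim follows.

Now suppose that some $h_m(\Gamma)$ is non-zero.
Choose $m$ minimal, and then the size $r$ maximal.
This is possible by the first step.

\emph{The group $h_m$ is the same for all configurations of size $r$.}
In (M1), the fiber of $C(\Gamma)\to C(\Gamma')$ belongs to a configuration of size $r+1$ with $\delta\ge\delta(\Gamma)$.
By the choice of $m$ and $r$, it has no homology in degrees $\le m+\delta(\Gamma)$.
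So $h_m(\Gamma)\cong h_m(\Gamma')$.
In (M2), we have $C(\Gamma_+)\simeq C(\Gamma_0)[-1]$, and so $h_m(\Gamma)\cong h_m(\Gamma_+)\cong h_m(\Gamma_0)$.

This reduces us to $D$ with $r$ handles of index $0$.
Here the $\theta$-structure is unique up to homotopy.
The morphism $\varphi$ lies in a fiber of
\[ \Map_R(Q,R^r[d])\simeq\Omega^\infty Q^{\oplus r}\longrightarrow\Omega^\infty\F(R^r[d]). \]
The source is connected and the target is simply connected, so $\varphi$ is unique up to homotopy as well.

It remains to observe that for the configuration formed by the $r$ handles of $V_r\subset D$, all edges of the cube are homology equivalences by Proposition~\ref{prop:base}.
Its group $h_m$ is therefore zero, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:sum}
For every $k$-connected punctured $\theta$-manifold $N$, the map $N\bs-\colon\cX_g(0)\to\cX_g(cN)$ is a stable equivalence.
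\end{corollary}

\begin{proof}
By duality, $H_i(N)=0$ for $i\ge l$ and $H_{l-1}(N)$ is free.
So $N$ is small, by Smale's theorem on minimal handle decompositions.
Put $Q=cN$.
By Theorem~\ref{thm:handles} it suffices to show that $N\bs-\colon\cX_g(0)\to\cX_g(Q;N,\mathrm{id})$ is an equivalence.

A manifold $W$ with an embedding of $N$ is the same as a decomposition $W=N\bs W'$.
The morphism $\gamma$ is a retraction of $\iota$, so it splits $Y=Q\oplus A$, with the form $q_N\oplus0$.
A morphism $\rho\colon Q\oplus cW'\to Q\oplus A$ of $\He$ over $Q$ consists of
\begin{itemize}
\item a map $a\colon Q\to A$ with a nullhomotopy of $(1\otimes a)(q_N)\in\Omega^{\infty+d}(Q\otimes_RA)$, and
\item a map $f\colon cW'\to A$ with a nullhomotopy of $f_*q_{W'}$.
\end{itemize}
Since $Q$ is Poincar\'e, $a\mapsto(1\otimes a)(q_N)$ is an equivalence, so the first choice is contractible.
The map $\rho$ is $l$-connected if and only if $f$ is.
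What remains is a point of $\cX_g(0)$.
\end{proof}

\section{Connected sums of products of spheres}\label{sec:main}

From now on $d=2n$.
Choose an $n$-connected map to $B'$ from a finite complex with one vertex whose other cells have dimensions $k<i\le n$.
We take a point if $B'$ is $n$-connected.
Thicken this complex to a $(d+1)$-dimensional $\theta'$-manifold, and let $N_0$ be the connected sum of its boundary with $D$.
Then $N_0$ is $k$-connected and $N_0\to B$ is $n$-connected.

Let $W_{h,1}=\#_h(S^n\times S^n)\setminus\mathring D^d$, with its standard $\theta$-structure.
We put
\[ N_h=N_0\bs W_{h,1},\qquad Q_h=cN_h,\qquad\mathrm U(R,\theta)=\colim_h\Aut_\He(Q_h). \]
Plus constructions are taken with respect to the maximal perfect subgroup.

Let $\cY$ be the colimit over $g$ and $h$ of the components of $N_h\bs M_{g,1}$ in $\cY_g$.
We have maps
\[ Z=\Omega^\infty_0\MT\theta\times\BGL(R)^+\longleftarrow\cY\xrightarrow{\ \chi\ }\BU(R,\theta). \]
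The left one is given by the Pontryagin--Thom construction and the module $A[-k]$.

\subsection{The total space}

\begin{theorem}[{Galatius--Randal-Williams \cite[Theorem 1.5]{GR2}}]\label{thm:GRW}
Let $\vartheta\colon E\to\mathrm{BO}(2n)$ with $E$ connected.
Let $\mathcal N$ be the moduli space of $\vartheta$-manifolds $W$ with a given non-empty boundary for which $W\to E$ is $n$-connected, and assume that $\mathcal N\ne\emptyset$.
After taking the colimit over adding admissible copies of $W_{1,1}$, the Pontryagin--Thom map $\mathcal N\to\Omega^\infty\MT\vartheta$ is acyclic.
\end{theorem}

Here a structure on $W_{1,1}$ is admissible if its restrictions to neighborhoods of the two standard spheres extend over $\RR^{2n}$.
This holds for the standard structure.

\begin{proposition}\label{prop:total}
The map $\cY\to Z$ is acyclic.
\end{proposition}

\begin{proof}
Let $A=R^g[k]$.
As $A$ is $(l-1)$-truncated, module maps $cW\to A$ are the same as maps $W\to\Omega^\infty A$ that are trivial on the boundary.
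Thus $\cY_g$ is a union of components of the $\GL_g(R)$-orbits of the moduli space for $\vartheta\colon B\times\Omega^\infty A\to\mathrm{BO}(d)$.

The map $N_h\to B$ is $n$-connected, $M_{g,1}\to\Omega^\infty A$ is $l$-connected, and $B\vee\Omega^\infty A\to B\times\Omega^\infty A$ is $2k$-connected.
So Theorem~\ref{thm:GRW} applies to $N_h\bs M_{g,1}$.
Its target splits equivariantly as
\[ \Omega^\infty\MT\vartheta\simeq\Omega^\infty\MT\theta\times\Omega^\infty(\MT\theta\wedge\Omega^\infty A). \]

We claim that our manifold lands in the zero component $J(A)$ of the second factor.
By the cofiber sequence $\Sigma^\infty B'_+\to\MT\theta\to\Sigma\MT\theta'$ of \cite{GMTW}, the group $\pi_0(\MT\theta\wedge\Omega^\infty A)$ injects into the reduced $\theta'$-bordism of $\Omega^\infty A$.
Surgery on the $l$-spheres of $M_{g,1}$ is a bordism over $\Omega^\infty A$ to $N_h$ with the constant map, which proves the claim.

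Let $\widetilde\Omega$ be the universal cover of $\Omega^\infty_0\MT\theta$.
After pulling back to the universal cover of $Z$, it remains to see that
\[ (\widetilde\Omega\times J(A))_{h\SL_g(R)}\longrightarrow\widetilde\Omega\times\BSL_g(R) \]
is a homology equivalence in the colimit.
Stabilization acts on $J(A)$ by the inclusion $A\to A\oplus R[k]$ followed by a translation, and the translation is homotopic to the identity.

Consider the kernels of $H_i(\widetilde\Omega\times J(A))\to H_i(\widetilde\Omega)$ as functors of $\pi_kA=\ZZ^g$.
They vanish at $0$, and they are polynomial.
Indeed, polynomial functors are closed under subquotients, extensions, $\otimes$, $\mathrm{Tor}$, and composition with $H_i(K(-,j))$ for $j\ge1$.
The homotopy groups of $\Omega^\infty A$ are additive functors.
The Serre and Atiyah--Hirzebruch spectral sequences then show in turn that $H_i(\Omega^\infty A)$, $\pi_iJ(A)$ and $H_i(J(A))$ are polynomial.
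We conclude by Lemma~\ref{lem:betley} and the Serre spectral sequence over $\BSL_g(R)$.
\end{proof}

The kernel of $\pi_1\cY\to\pi_1Z$ is therefore perfect.
So $\chi$ extends to a map $Z\to\BU(R,\theta)^+$, which we also call $\chi$.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $k<l\le2k-3$ with $k+l$ even.
Then $\BDiff^\theta_\partial(M_{\infty,1})^+$ is equivalent to the base point component of the fiber of
\[ \chi\colon\Omega^\infty_0\MT\theta\times\BGL(R)^+\longrightarrow\BU(R,\theta)^+. \]
\end{theorem}

\begin{proof}
Let $\cX=\colim_h\cX_\infty(Q_h)$, and let $\cX^0$ be its base point component.
By Corollary~\ref{cor:sum} and Lemma~\ref{lem:zero}, the map $\BDiff^\theta_\partial(M_{\infty,1})\to\cX^0$ is a homology equivalence.

We first show that $\pi_0\mathrm U(R,\theta)$ acts on $H_*(\cX)$ through an abelian group.
By Corollary~\ref{cor:sum} for $N_h$ and for $N_h\bs N_h$, the two maps $\cX_\infty(Q_h)\to\cX_\infty(Q_h\oplus Q_h)$ are homology equivalences.
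They induce the same isomorphism, since they agree on $\cX_\infty(0)$.
Under this isomorphism, automorphisms $\psi$ and $\psi'$ of $Q_h$ act as $\psi\oplus1$ and $1\oplus\psi'$ respectively.
Their actions therefore commute.

Hence the maximal perfect subgroup $P\subseteq\pi_0\mathrm U(R,\theta)$ acts trivially on $H_*(\cX)$, and in particular preserves $\cX^0$.
Let $\BU_P$ be the corresponding cover of $\BU(R,\theta)$, so that $\BU_P^+$ is the universal cover of $\BU(R,\theta)^+$.
Let $\cY_P$ and $Z_P$ be the induced connected covers of $\cY$ and $Z$.
The fiber of $\cY_P\to\BU_P$ is $\cX^0$.
The fiber $\mathcal F$ of $Z_P\to\BU_P^+$ is the component in the statement.

We obtain a map
\[ \cY_P\longrightarrow Z_P\times_{\BU_P^+}\BU_P \]
over $\BU_P$, which is $\cX^0\to\mathcal F$ on fibers.
It is a homology equivalence, since both sides map acyclically to $Z_P$.
The group $P$ acts trivially on the homology of both fibers, and so nilpotently on $H_*(\mathcal F,\cX^0)$.
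The lowest non-zero group $H_i(\mathcal F,\cX^0)$ would thus have non-zero coinvariants, contradicting the relative Serre spectral sequence.
So $\cX^0\to\mathcal F$ is a homology equivalence.

The space $\mathcal F$ is nilpotent because $Z_P$ is.
The space $\BDiff^\theta_\partial(M_{\infty,1})^+$ is an H-space, by the group completion theorem \cite{RW} for the homotopy commutative monoid $\coprod_g\BDiff^\theta_\partial(M_{g,1})$.
The induced homology equivalence between them is therefore an equivalence.
\end{proof}

Let $\mathcal{GW}(R;\F)$ be the Grothendieck--Witt space \cite{CDH2} of the Poincar\'e structure $\F$.

\begin{theorem}\label{thm:gw}
If $B'$ is $n$-connected, then $\BU(R,\theta)^+\simeq\mathcal{GW}(R;\F)_0$.
\end{theorem}

\begin{proof}
We use the weight theorem of Hebestreit--Steimle \cite{HS}.
It concerns a Poincar\'e category with an exhaustive weight structure whose heart is preserved by the duality and has connective spectra of forms.
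It says that the Grothendieck--Witt space is then the group completion of the space $\Pn^\heartsuit$ of Poincar\'e objects in the heart.

We take as heart the free modules $X$ of weight $n$.
There is a fiber sequence
\begin{equation}\label{eq:quad} \Sigma^{-d}(X\otimes_RX)_{hC_2}\to\F(X)\to\Sigma^{-d}X\otimes_R\Lambda. \end{equation}
The left term is connective.
The right term is $1$-connective, since $\Lambda$ is $(n+1)$-connective.
So the weight theorem applies.

Moreover, every component of $\Pn^\heartsuit$ comes from a unimodular $(-1)^n$-quadratic form over $\ZZ$, and is thus a summand of a hyperbolic form.
The object $Q_1=cW_{1,1}$ is hyperbolic, because neighborhoods of its two spheres $\theta$-embed into $D$.
Hence the $Q_h=Q_1^{\oplus h}$ are cofinal, and we conclude by the group completion theorem \cite{RW}.
\end{proof}

\subsection{Inverting two}\label{sec:odd}

\begin{proof}[Proof of Corollary~\ref{C}]
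Let $B'$ be a point.
Then $B=S^d$ and $\MT\theta\simeq\Sph^{-d}\oplus\Sph$.

\emph{The target of $\chi$.}
The module $\Lambda$ is $(l+1)$-connective, and its homotopy groups inject into those of $R^{tC_2}$.
These are finite $2$-groups, as $R$ is truncated.
By \eqref{eq:quad}, the map to $\Pn^\heartsuit$ from its analog for quadratic forms has connected $\ZZ\half$-acyclic fibers.
So after inverting $2$ we may use quadratic forms.

Away from $2$, the forgetful and bordism maps split Grothendieck--Witt groups as the sum of the invariant part of K-theory and L-theory \cite{CDH2}.
The quadratic L-groups of a connective ring spectrum depend only on $\pi_0$ \cite{CDH3}.
Thus, for $j\ge1$,
\[ \pi_j\big(\BU(R,\theta)^+\big)\half\cong K_j(R)^+\oplus L_{j+d}(\ZZ)\half, \]
where $K_j(R)^+$ is the $(+1)$-eigenspace of the duality $x\mapsto\bar x$.

\emph{The map $\chi$.}
The group $L_{j+d}(\ZZ)\half$ is torsion-free, and zero for odd $j$.
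For even $j>0$, the group $\pi_jZ$ is torsion, by $K_j(R)_\QQ\cong K_j(\ZZ)_\QQ$ and \cite{Bor}.
So the L-theory component of $\chi_*$ vanishes.

For the other component, note that $cW$ is naturally filtered with quotients $A^\vee[d]$, $Q$ and $A$.
By additivity,
\[ [Q]=[cW]-[A]-[A^\vee[d]] \]
as maps from $\cY_g$ to the K-theory space of $R$.
By the index theorem of Dwyer--Weiss--Williams \cite{DWW}, the K-theory class of the fiberwise suspension spectrum of a smooth bundle is the image of its Becker--Gottlieb transfer under the unit map.
The transfer factors through the Pontryagin--Thom map.
So $[cW]$ factors through $\Omega^\infty\MT\theta$, up to a constant.

These identities hold at each finite stage of $\cY$.
They therefore hold on the stable homotopy groups of $\cY$, which are those of $Z$, and hence on $\pi_*Z$.
We find that
\[ \chi_*(m,x)=\big(t(m)-(-1)^k(x+\bar x),\,0\big)\qquad\text{for }m\in\pi_j\MT\theta\half,\ x\in K_j(R)\half, \]
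for some homomorphism $t$.
Its cokernel is $L_{j+d}(\ZZ)\half$ and its kernel is isomorphic to $\pi_j\MT\theta\half\oplus K_j(R)^-$.
With Theorem~\ref{thm:main}, this proves (1).

The kernel contains $(0,x)$ for all $x\in K_j(R)^-$, and the map to $\BGL(R)^+$ does not depend on the framing.
This proves the first claim of (2).
Duality acts by $-1$ on $K_j(\ZZ)_\QQ$ for $j>0$ \cite{FH}.
So $\BDiff_\partial(M_{\infty,1})^+\to\BGL(\ZZ)^+$ is a map between H-spaces that is surjective on rational homotopy groups.
It is therefore injective on rational cohomology.
\end{proof}

\end{document}
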